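\documentclass[10pt, oneside]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\renewcommand{\d}{\mathrm d}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\ee}{\mathbf e}
\newcommand{\tn}{\tilde n}
\newcommand{\SL}{\mathrm{SL}_2(\ZZ)}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\area}{Area}
\DeclareMathOperator{\tree}{tree}

\begin{document}

\title{S-Duality, Oblique Confinement and the Coulomb Phase\\ in an Interacting Abelian Gauge Theory}
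\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study four-dimensional $\ZZ_N$ lattice gauge theory with a $\theta$-term, for $N$ even. This is Maxwell theory coupled to dynamical charges, monopoles and dyons. We give an exponentially local action for which $\SL$ duality is exact, and for this action we prove the phase diagram predicted by Cardy and Rabinovici in 1982, outside collars of bounded hyperbolic width around the predicted phase boundaries. At each rational value of $\theta/2\pi$ there is a massive phase exhibiting 't~Hooft's oblique confinement: a Wilson--'t~Hooft operator obeys an area law exactly when it is not mutually local with the condensed dyon. For large $N$ these phases are separated by a Coulomb phase with a massless photon, which we construct for all $\theta$ although the Boltzmann weights are complex.
\end{abstract}

\tableofcontents

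\section{Introduction and Motivation}
Our goal is to use S-duality to determine the phases of a four-dimensional gauge theory which is \emph{not} free. For free abelian theories the duality is well understood. Witten \cite{Witten} and Verlinde \cite{Verlinde} established it for partition functions. Elliott \cite{Elliott} realized it as a Fourier transform of local observables which exchanges Wilson and 't~Hooft operators. There are also Lorentzian \cite{BBSS} and derived-geometric \cite{EGSW} versions. Since Montonen and Olive \cite{MO}, however, the main attraction of S-duality has been the hope that it controls theories with dynamical charges and monopoles at strong coupling.

The basic abelian theory of this kind is the model of Cardy and Rabinovici \cite{CR}. It is a compact $U(1)$ lattice gauge theory with coupling $g$ and vacuum angle $\theta$, containing monopoles and matter of charge $N$. Equivalently, it is a $\ZZ_N$ gauge theory in Villain form. Write
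\[\tau=\tau_1+i\tau_2=\frac{\theta}{2\pi}+\frac{2\pi i}{Ng^2},\qquad
\lambda_{p,q}(\tau)=\frac{N|p+q\tau|^2}{\tau_2},\qquad
\lambda(\tau)=\min_{(p,q)\in\ZZ^2\setminus0}\lambda_{p,q}(\tau).\]
By the Witten effect \cite{Dyons}, $\lambda_{p,q}$ is proportional to the self-energy of a dyon made of $p$ charges and $q$ monopoles. Comparing energy with entropy, Cardy and Rabinovici predicted that the lightest dyon condenses when $\lambda(\tau)$ is below a constant, and that otherwise the theory is in a Coulomb phase. Condensation of $(1,0)$ gives the Higgs phase and condensation of $(0,1)$ gives confinement. The other condensates give the \emph{oblique} confinement proposed by 't~Hooft \cite{tHooft}. Cardy \cite{Cardy} observed that the picture is invariant under $\SL$ if one ignores the difference between the lattice and its dual.

This phase diagram has remained a conjecture; Honda and Tanizaki \cite{HT} review it and test it against anomaly matching. At $\theta=0$ the weights are positive. There the massive phases are accessible to convergent expansions \cite{OS}, and the Coulomb phase for large $N$ is a theorem of Fr\"ohlich and Spencer \cite{FS}, following Guth \cite{Guth}. For $\theta\neq0$, recent work has concentrated on making the duality exact. Anosova, Gattringer and Sulejmanpasic \cite{AGS} found an exponentially local self-dual action and coupled it to matter. Aoki, Kikukawa and Takemoto \cite{AKT} obtained exact $\SL$ duality for the free lattice theory with loop operators, and Katayama and Tanizaki \cite{KT} treated the two-dimensional analogue of the model. To our knowledge, neither oblique confinement nor a Coulomb phase at generic $\theta$ has been proved in four dimensions in the presence of dynamical charges and monopoles. The weights are complex, so correlation inequalities and convexity are unavailable. In the Coulomb phase the forces between small loops are also not absolutely summable.

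In Section \ref{sec:model} we define a discretization of the model on a torus of side $L$. It has a partition function $Z(\tau)$, a field strength $F$, and Wilson--'t~Hooft operators $W_{e,m}(\gamma)$, where $(e,m)\in\ZZ^2$ and $\gamma$ is a rectangle of perimeter $|\gamma|$. Throughout, $c$ and $K$ denote positive absolute constants whose values may change from line to line. In particular they do not depend on $N$, $\tau$, $L$ or $\gamma$. We will prove the following.

\begin{theorem}\label{main}
There are constants $0<\lambda_-<\lambda_+$ such that the following hold for every even $N\ge2$.
\begin{enumerate}
\item \emph{(S-duality.)} For $G=\left(\begin{smallmatrix}r&s\\ q&p\end{smallmatrix}\right)\in\SL$ we have $Z(G\tau)=|q\tau+p|^{3L^4}Z(\tau)$. When $Z(\tau)\ne0$,
\[\langle W_{e,m}(\gamma)\rangle_{G\tau}=\langle W_{pe+sm,\;qe+rm}(\gamma)\rangle_\tau .\]
\item \emph{(Higgs, confining and oblique confining phases.)} Suppose that $\lambda_{p,q}(\tau)\le\lambda_-$ for a coprime pair $(p,q)$. Then $Z(\tau)\neq0$ for large $L$, and the truncated correlation functions of $F$ of each order decay exponentially, uniformly in $L$. For each $\gamma$ and all sufficiently large $L$,
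\begin{align*}
e^{-K|\gamma|}\le|\langle W_{e,m}(\gamma)\rangle_\tau|&\le e^{K|\gamma|}&&\text{if }pm\equiv qe \pmod N,\\
|\langle W_{e,m}(\gamma)\rangle_\tau|&\le e^{-c\area(\gamma)/\lambda_{p,q}(\tau)}&&\text{otherwise.}
\end{align*}
\item \emph{(Coulomb phase.)} Suppose that $\lambda(\tau)\ge\lambda_+$. Then $Z(\tau)\ne0$, and the two-point function of $F$ at momentum $k\in[-\pi,\pi]^4$ is
\[g^2\big(P(k)+O(|k|)+O(e^{-c\lambda(\tau)})\big),\]
with absolute implied constants. Here $P(k)$ is the free Maxwell propagator, namely the orthogonal projection of $\bigwedge^2\RR^4$ onto $k\wedge\RR^4$. In particular the two-point function is not absolutely summable in any infinite-volume limit.

Moreover every $W_{e,m}$ obeys a perimeter law in the mean. That is, for each compact set $\mathcal K\subset\{\lambda\ge\lambda_+\}$ there is $K'=K'(N,e,m,\mathcal K)$ such that, for each $\gamma$ and all sufficiently large $L$,
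\[\int_{\mathcal K}\Big|\log|\langle W_{e,m}(\gamma)\rangle_\tau|\Big|\,d\tau_1\,d\tau_2\le K'|\gamma| .\]
\end{enumerate}
\end{theorem}

The set $\{\lambda_{p,q}\le\lambda_-\}$ is a horodisc based at the cusp $-p/q$. So the theorem identifies the phase everywhere in the upper half-plane, apart from collars of hyperbolic width $\log(\lambda_+/\lambda_-)$ around these horodiscs. This is the Cardy--Rabinovici criterion up to the value of its constant. One consequence is that the strong coupling limit depends on the arithmetic of $\theta$.

\begin{corollary}\label{arith}
Let $N\ge2\lambda_+$ be even, fix $\theta$, and let $g\to\infty$.
\begin{enumerate}
\item If $\theta/2\pi=-p/q$ in lowest terms, the theory is eventually in the massive phase labelled by $(p,q)$.
\item For almost every $\theta$, the theory alternates infinitely often between massive phases and the Coulomb phase.
\item If $\theta/2\pi=(1+\sqrt5)/2$, the theory has a massless photon for every $g^2\ge2\pi\lambda_+/N^2$.
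\end{enumerate}
\end{corollary}

\begin{remark}
Let us be precise about the scope of these results. Cardy and Rabinovici allow an arbitrary short-range kernel in the $\theta$-term. We make a specific choice of $\theta$-term, and we also put an exponentially decaying form factor $1+O(|k|)$ into the kinetic term. We do not prove that the phase diagram is independent of these choices. We say nothing about the collars, about odd $N$, or about continuum limits. The word ``massive'' refers to exponential decay of correlations. Finally, the photon is constructed at every point of the Coulomb region, but the perimeter law there is proved only after averaging over $\tau$.
\end{remark}

The paper is organized as follows. In Section \ref{sec:model} we construct the action. The $\theta$-term is a lattice Pontryagin square, as in \cite{AKT} (see also \cite{JS}). This quadratic form is nondegenerate at every momentum, so its sign can serve as a local Hodge star, much as a sign function is used in the overlap Dirac operator \cite{Neuberger}. Poisson summation then turns the theory into a gas of dyon loops in which S-duality is visible, giving an exact form of Cardy's argument.

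Section \ref{sec:tools} contains two tools for handling complex weights. One is the cluster expansion. The other is a non-vanishing theorem for even perturbations of a complex Gaussian, which needs only an operator bound on the covariance.

In Section \ref{sec:coulomb} we construct the Coulomb phase, which is the hardest part of the argument. The obstacle particular to our setting is that electric and magnetic loops see each other's Dirac sheets, so the obvious covariance does not satisfy the required bound. We avoid this by ordering the loops by size, and always integrating the field of the larger loop over the sheet of the smaller. Finally, in Section \ref{sec:massive} we expand around the Higgs phase and use S-duality to carry the result to every cusp.

\section{An Exactly Self-Dual Lattice Gauge Theory}\label{sec:model}
\subsection{Cochains and the Topological Charge}
Let $X=(\ZZ/L)^4$, with $L\ge100$, and give $X$ the $\ell^\infty$ distance. A \emph{$j$-cochain} is a function $a=\sum_Ia_I\ee_I\colon\ZZ^4\to\bigwedge^j\RR^4$ which changes sign under translation by $L$ in each coordinate direction. These are the charge-conjugation-periodic boundary conditions of \cite{KW}. The support of a cochain is a subset of $X$, and $\langle a,b\rangle$ and $\|a\|$ denote the $\ell^2$ inner product and norm, summed over $X$. We write $C^j$ for the space of $j$-cochains, and add the subscripts $\cl$ and $\ZZ$ for closed and for integer-valued cochains.

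Let $T_\mu a(x)=a(x+\hat\mu)$ and $T=T_1T_2T_3T_4$, and let $\iota_\mu$ be contraction with the $\mu^{\text{th}}$ basis vector. The differential is $\d=\sum_\mu\ee_\mu\wedge(T_\mu-1)$, and $\|\d\|\le4$. The allowed momenta lie in $\frac{2\pi}L(\ZZ+\frac12)^4$ and are never zero. Hence $(C^\bullet,\d)$ is exact, $\dim C^2_\cl=3L^4$, and the group $C^3_{\cl,\ZZ}/\d C^2_\ZZ$ is finite.

For cochains of complementary degrees, the cup product pairing is defined by
\[(a,b)\,\ee_{1234}=\sum_{x\in X}\sum_{I,J}a_I(x)\,b_J\Big(x+\sum_{\mu\in I}\hat\mu\Big)\,\ee_I\wedge\ee_J .\]
It is unimodular on integer cochains. If $a$ has degree $j$, shifting the summation variable gives
\begin{equation}\label{cup}
(\d a,b)=-(-1)^j(a,\d b),\qquad(b,a)=(-1)^j(Ta,b),\qquad(\iota_\mu a,b)=-(-1)^j(a,T_\mu^{-1}\iota_\mu b).
\end{equation}
The pairing fails to be symmetric because of the translation $T$. We correct this using the operators
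\[h_1=\sum_\mu T_1\cdots T_{\mu-1}\,\iota_\mu,\qquad h_2=\sum_\mu T_{\mu+1}\cdots T_4\,\iota_\mu,\qquad h=\tfrac12(h_1+h_2),\]
which satisfy $\d h_i+h_i\d=T-1$ by telescoping.

\begin{definition}
The \emph{topological charge} is the bilinear form $Q(a,b)=(a+h\d a,b)$ on $C^2$.
\end{definition}

We use the same letter for a symmetric form and the associated operator, and we write $Q(a)=Q(a,a)$.

\begin{lemma}\label{Qlemma}
The form $Q$ is symmetric, and $Q(a,b)=0$ if the supports of $a$ and $b$ are at distance more than $3$. For integer cochains, $Q(a)$ and $2Q(a,b)$ are integers. The symbol $Q(k)$ is invertible for every $k\in[-\pi,\pi]^4$, and $Q(0)$ is the Hodge star on $\bigwedge^2\RR^4$.
\end{lemma}

\begin{proof}
For $J\in C^3$ and $b\in C^2$, the identities \eqref{cup} give $(h_1J,b)=(J,T^{-1}h_2b)=-(h_2b,J)$. Therefore
\[(h_1\d a,b)=-(\d h_2b,a)=-(Tb-b-h_2\d b,a)=-(a,b)+(b+h_2\d b,a).\]
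In other words $(a+h_1\d a,b)=(b+h_2\d b,a)$. This shows that $Q$ is symmetric and that $Q(a)=(a+h_1\d a,a)$, from which the integrality statements follow. The range of $Q$ and the value of $Q(0)$ are clear from the definition.

These are identities between symbols, so they also apply to plane waves of any momentum $k$, paired with plane waves of momentum $-k$. Suppose such a wave $a$ lies in the kernel of $Q$. Then $0=Q(\d\phi,a)=(\phi,\d a)$ for all $\phi$, so $\d a=0$. It follows that $(a,b)=Q(a,b)=0$ for all $b$, so $a=0$.
\end{proof}

\begin{definition}
Let $H=(Q^2)^{1/2}$. The \emph{lattice Hodge star} is the involution $\ast=H^{-1}Q$.
\end{definition}

By Lemma \ref{Qlemma} and compactness of the momentum torus, there is an absolute constant $c_0>0$ with $c_0\le H\le K$. The symbols of $H$ and $Q^{-1}$ are analytic near the real torus, so their kernels decay exponentially, uniformly in $L$. We also have $H(k)=1+O(|k|)$.

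Write $a=a_\parallel+a_\perp$, where $a_\parallel$ is closed and $a_\perp$ is $H$-orthogonal to $C^2_\cl$. Both projections have norm at most $K$. Since $Q(\d\phi,b)=(\phi,\d b)$, the space $C^2_\cl$ is its own annihilator under $Q$. So $\ast$, which preserves $H$ and $Q$, exchanges the two summands, and $Q$ vanishes on each of them. In particular
\begin{equation}\label{split}
Q(a,b)=Q(a_\perp,b)+Q(a,b_\perp).
\end{equation}

\subsection{The Action Functional and the Observables}
From now on $N$ is even. The configurations of $\ZZ_N$ Villain gauge theory, modulo gauge transformations, form the lattice
\[\Lambda=C^2_{\cl,\ZZ}+NC^2_\ZZ .\]
The field strength of $b\in\Lambda$ is $F=2\pi b/N$, and its monopole current is $\d b/N$.

\begin{definition}
The \emph{action} is
\[S_\tau(b)=\frac\pi N\big(\tau_2H(b)-i\tau_1Q(b)\big)=\frac1{2g^2}Q(F,\ast F)-\frac{iN\theta}{8\pi^2}Q(F,F).\]
For $\alpha,\beta\in C^2$ we set
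\[Z(\tau;\alpha,\beta)=\sum_{b\in\Lambda}\exp\Big(-S_\tau(b+\beta)+\frac{2\pi i}NQ\big(\alpha,b+\tfrac12\beta\big)\Big),\qquad Z(\tau)=Z(\tau;0,0).\]
If $Z(\tau)\neq0$, then $\langle-\rangle_\tau$ denotes expectation for the complex weights $e^{-S_\tau(b)}/Z(\tau)$.
\end{definition}

Let $\sigma$ be $\ee_{34}$ times the indicator function of $\{1,\dots,r_1\}\times\{1,\dots,r_2\}\times\{0\}^2$, extended antiperiodically. Its differential $\gamma=\d\sigma$ is a rectangular loop on the dual lattice, with $\area(\gamma)=r_1r_2$ and $|\gamma|=2(r_1+r_2)=\|\gamma\|^2$. Rectangles in other positions and coordinate planes are treated in the same way.

\begin{definition}
The \emph{Wilson--'t~Hooft operator} of charge $(e,m)\in\ZZ^2$ has expectation value
\[\langle W_{e,m}(\gamma)\rangle_\tau=Z(\tau;e\sigma,m\sigma)/Z(\tau).\]
\end{definition}

By the definition of $Q$,
\begin{equation}\label{dress}
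Q(\sigma,b)=(\sigma,b)+(h\gamma,b).
\end{equation}
The first term is the flux of $b$ through a rectangle, and the second involves only sites near $\gamma$. So $W_{e,0}$ is the usual Wilson loop of charge $e$, with a local dressing along the loop. The shift by $m\sigma$ imposes $\d b\equiv m\gamma\pmod N$, which is the usual 't~Hooft loop.

\subsection{The Dyon Gas and S-Duality}
Let $\mathcal V=C^2\oplus C^2$. We think of $\Sigma=(\tn,n)\in\mathcal V$ as a pair of Dirac sheets, electric and magnetic, bounded by the current $\d\Sigma$. Let $\mathcal S=(C^2_\ZZ/C^2_{\cl,\ZZ})^2$ be the group of integer sheets modulo closed ones. Define
\begin{align*}
E_\tau(\Sigma)&=\pi N\big(\tau_2H(n_\perp)+\tau_2^{-1}H(\tn_\perp+\tau_1n_\perp)\big),\\
B(\Sigma,\Sigma')&=N\big(Q(n,\tn'_\perp)-Q(\tn,n'_\perp)\big),\\
\omega(\Sigma)&=e^{-2\pi iNQ(n,\tn_\perp)}=(-1)^{NQ(n,\tn)}e^{-\pi iB(\Sigma,\Sigma)}\qquad(\Sigma\text{ integer}).
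\end{align*}
Thus $E_\tau$ is the Coulomb energy, and $B(\Sigma,\Sigma')$ is the flux through $\Sigma$ of the field of the current $\d\Sigma'$. The phase $\omega$ is an even function on $\mathcal S$. Using \eqref{split}, and the fact that $NQ$ is integral, we find for integer sheets
\begin{equation}\label{cocycle}
\omega(\Sigma+\Sigma')=\omega(\Sigma)\,\omega(\Sigma')\,e^{-2\pi iB(\Sigma,\Sigma')}.
\end{equation}
The failure of $B$ to be symmetric is an intersection form of finite range:
\begin{equation}\label{flip}
B(\Sigma,\Sigma')-B(\Sigma',\Sigma)=I(\Sigma,\Sigma'):=N\big(Q(n,\tn')-Q(\tn,n')\big).
\end{equation}

\begin{prop}\label{gas}
Put $Y=(\alpha,\beta)/N\in\mathcal V$. There is a constant $z_0>0$, depending only on $N$ and $L$, such that
\[Z(\tau;\alpha,\beta)=z_0\,\tau_2^{-3L^4/2}\,e^{-\pi iB(Y,Y)}\sum_{\Sigma\in\mathcal S}\omega(\Sigma)\,e^{-E_\tau(\Sigma+Y)-2\pi iB(Y,\Sigma)} .\]
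\end{prop}

\begin{proof}
Write $b=f+Nn$, where $f\in C^2_{\cl,\ZZ}$ and $n$ runs over representatives of $C^2_\ZZ/C^2_{\cl,\ZZ}$. The sublattice $C^2_{\cl,\ZZ}\subset C^2_\ZZ$ is primitive, and is its own annihilator for the unimodular cup pairing. Its dual lattice is therefore $C^2_\ZZ/C^2_{\cl,\ZZ}$. Poisson summation replaces the sum over $f$ by a constant times $\sum_{\tn}\int_{C^2_\cl}df\,e^{2\pi iQ(f,\tn)}$.

Put $\Sigma=(\tn,n)$, $(\tn',n')=\Sigma+Y$ and $f'=f+Nn'_\parallel$, so that $b+\beta=f'+Nn'_\perp$. The exponent becomes
\begin{multline*}
-\frac{\pi\tau_2}NH(f')-\pi N\tau_2H(n'_\perp)+2\pi iQ(f',\tn'_\perp+\tau_1n'_\perp)\\
-2\pi iNQ(n',\tn_\perp)+2\pi iQ(\alpha,n'_\perp)-\frac{\pi i}NQ(\alpha,\beta).
\end{multline*}
Since $Q(f',a_\perp)=H(f',\ast a_\perp)$ and $\ast a_\perp$ is closed, integrating the first line over $f'$ gives a constant times $\tau_2^{-3L^4/2}e^{-E_\tau(\Sigma+Y)}$. By \eqref{split}, the exponential of the second line is $\omega(\Sigma)e^{-2\pi iB(Y,\Sigma)-\pi iB(Y,Y)}$.
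\end{proof}

\begin{corollary}\label{duality}
For $G=\left(\begin{smallmatrix}r&s\\ q&p\end{smallmatrix}\right)\in\SL$ and all $\alpha,\beta\in C^2$,
\[Z(G\tau;\alpha,\beta)=|q\tau+p|^{3L^4}Z(\tau;\,p\alpha+s\beta,\;q\alpha+r\beta).\]
In particular, part 1 of Theorem \ref{main} holds.
\end{corollary}

\begin{proof}
Let $\Sigma^G=(p\tn+sn,q\tn+rn)$. Then $E_{G\tau}(\Sigma)=E_\tau(\Sigma^G)$, and $B$ is invariant because $G$ has determinant one. The sign $(-1)^{NQ(n,\tn)}$ is invariant under $(\tn,n)\mapsto(-n,\tn)$. It is also invariant under $(\tn,n)\mapsto(\tn+n,n)$, because $NQ(n)$ is even. So $\omega$ is invariant, and the claim follows from Proposition \ref{gas}.
\end{proof}

\begin{remark}
The form $Q/N$ makes $\Lambda$ an even unimodular lattice of signature $(3L^4,3L^4)$, and $Z$ is its Siegel theta function. Corollary \ref{duality} is then the classical transformation law \cite[Theorem 4.1]{Borcherds}. What matters for us is that both the quadratic form and its majorant $H$ are local.
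\end{remark}

\section{Expectation Values with Complex Weights}\label{sec:tools}
\subsection{The Cluster Expansion}
Consider a countable set of \emph{polymers} $P$, each with a non-empty support in $X$ and an activity $z(P)\in\CC$. Fix $R\ge1$, and call two polymers \emph{compatible} if their supports are at distance more than $R$. A \emph{cluster} is a finite sequence of polymers whose incompatibility graph is connected. Its support is the union of the supports of its members. We use the following form of the Koteck\'y--Preiss theorem \cite{KP,Ueltschi}.

\begin{theorem}\label{KP}
Suppose we are given numbers $D(P)\ge0$ such that, for every site $x$,
\[\sum_{P\,:\,\dist(x,\supp P)\le R}|z(P)|\,e^{|\supp P|+D(P)}\le1 .\]
Then the sum of $\prod z(P)$ over all sets of pairwise compatible polymers equals $\exp\sum_{\mathcal C}\varphi(\mathcal C)$. Here $\mathcal C$ runs over clusters, and $\varphi(\mathcal C)$ is the product of the activities in $\mathcal C$ times a coefficient depending only on its incompatibility graph. Moreover, for every $x$,
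\[\sum_{\mathcal C\,:\,x\in\supp\mathcal C}|\varphi(\mathcal C)|\exp\Big(\sum_{P\in\mathcal C}D(P)\Big)\le1 .\]
\end{theorem}

\subsection{Even Perturbations of a Complex Gaussian}
Small current loops interact like dipoles, so Theorem \ref{KP} does not apply to them. Dipole gases are traditionally treated by the renormalization group \cite{GK,BY}. We will use a shorter argument assembled from known ideas. We remove variables one at a time while controlling logarithmic derivatives, as in the barrier method of Marcus, Spielman and Srivastava \cite{MSS}, and each step is an instance of Bohr's inequality for power series \cite{Bohr}. Barvinok \cite{Barvinok} proved non-vanishing results under operator norm hypotheses in a determinantal setting.

Let $C$ be a complex symmetric $n\times n$ matrix with $\re C$ positive definite. Let $M_1,\dots,M_n\ge1$, and put $\|y\|_M^2=\sum_jM_j^{-2}|y_j|^2$. A dot denotes the complex bilinear product. Call a pair $(u,\rho)\in\CC^n\times\RR$ \emph{admissible} if
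\begin{equation}\label{adm}
\|C\nu+u\|_M^2\le\bar\nu\cdot(\re C)\nu+2\re\nu\cdot\re u+\rho\qquad\text{for all }\nu\in\CC^n .
\end{equation}

\begin{theorem}\label{key}
Suppose that $(0,0)$ is admissible, and let $v_j\in\CC$ satisfy $|v_j|\le M_j^{-4}/100$. Put
\[\mathcal Z(u)=\sum_{\nu\in\{0,\pm1\}^n}\Big(\prod_jv_j^{|\nu_j|}\Big)e^{-\frac12\nu\cdot C\nu-u\cdot\nu}.\]
Then $\mathcal Z(0)\ne0$, and $|\mathcal Z(u)|\le e^{\rho/2}|\mathcal Z(0)|$ for every admissible pair $(u,\rho)$.
\end{theorem}

\begin{proof}
Let $M=\mathrm{diag}(M_j)$, $A=M^{-1}CM^{-1}$ and $u'=M^{-1}u$. With $y=M\nu$, condition \eqref{adm} reads
\begin{equation}\label{adm2}
\|Ay+u'\|^2\le\bar y\cdot(\re A)y+2\re y\cdot\re u'+\rho .
\end{equation}
For the pair $(0,0)$ this gives $\re A^{-1}\ge1$ and $\|1-A\|\le1$. Let $\mu$ be the complex measure on $\RR^n$ with integral one and density proportional to $e^{-\xi\cdot A^{-1}\xi/2}$. Then
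\[\mathcal Z(u)=\int O(\xi)\prod_j\big(1+2v_j\cos(M_j\xi_j)\big)\,d\mu,\qquad O(\xi)=e^{i\xi\cdot A^{-1}u'+\frac12u'\cdot A^{-1}u'}.\]

\emph{Step 1: one variable.} We write $f_l$ for the Taylor coefficients of a holomorphic function $f(t)$ on the unit disc. Cauchy's estimate on the circle of radius $l/(l+1)$ shows that
\begin{equation}\label{coef}
|f(t)|\le(1-|t|)^{-1/2}\text{ for all }t\quad\Longrightarrow\quad|f_l|\le e\sqrt{l+1}.
\end{equation}
The generating function of the even Hermite polynomials is the Gaussian
\[k_t(\xi)=(1+t)^{-1/2}\exp\frac{t\xi^2}{2(1+t)}=\sum_{l\ge0}\frac{\mathrm{He}_{2l}(\xi)}{2^l\,l!}\,t^l,\qquad|k_t(\xi)|\le(1-|t|)^{-1/2}e^{\xi^2/4}.\]
Define a linear functional by
\[\mathcal L_jf=f_0+2v_j\sum_{l\ge0}w_lf_l,\qquad w_l=(-1)^le^{-M_j^2/2}\,\frac{(M_j^2/2)^l}{l!}\cdot\frac{4^l}{\binom{2l}l}.\]
The Hermite expansion of the cosine says that $\mathcal L_jk_t(\xi)=1+2v_j\cos(M_j\xi)$.

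We claim that if $p$ is holomorphic with $p(0)=1$ and $|p(t)|\le(1-|t|)^{-1/2}$, then
\begin{equation}\label{bohr}
\mathcal L_jp\neq0,\qquad\text{and}\qquad|\mathcal L_j(fp)|\le|\mathcal L_jp|\ \text{ for all holomorphic $f$ with }|f|\le1 .
\end{equation}
Indeed, $|w_l|$ is at most $2\sqrt{l+1}$ times the Poisson weight with mean $M_j^2/2$. By \eqref{coef} and the second moment of the Poisson distribution,
\[|\mathcal L_jp-1|+\sum_{i\ge1}|\mathcal L_j(t^ip)|\le2e|v_j|\sum_l|w_l|(l+1)^{3/2}\le11e\,|v_j|M_j^4\le\tfrac13 .\]
So $|\mathcal L_jp|\ge\frac23$ and $\sum_{i\ge1}|\mathcal L_j(t^ip)|\le\frac12|\mathcal L_jp|$. Carath\'eodory's inequality gives $|f_i|\le2(1-|f_0|)$ for $i\ge1$. Therefore $|\mathcal L_j(fp)|\le\big(|f_0|+(1-|f_0|)\big)|\mathcal L_jp|$, which is \eqref{bohr}.

\emph{Step 2: the statement to be propagated.} For $0\le m\le n$, and $t_{m+1},\dots,t_n$ in the unit disc, put
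\[P_m=\int\prod_{j\le m}\big(1+2v_j\cos(M_j\xi_j)\big)\prod_{j>m}k_{t_j}(\xi_j)\,d\mu .\]
Let $P^O_m$ be the same integral with $O$ inserted. The density of $\mu$ is bounded by a multiple of $e^{-\|\xi\|^2/2}$. So \eqref{coef} and dominated convergence show that these functions are holomorphic. They also show that $P_m$, $P_m^O$ and $\partial_{t_j}P_m$ are obtained from $P_{m-1}$, $P^O_{m-1}$ and $\partial_{t_j}P_{m-1}$ by applying $\mathcal L_m$ in the variable $t_m$. We will prove by induction on $m$ that
\begin{equation}\label{induct}
P_m\ne0,\qquad2(1-|t_j|)\,|\partial_{t_j}P_m|\le|P_m|\ \ (j>m),\qquad|P^O_m|\le e^{\rho/2}|P_m| .
\end{equation}
The case $m=n$ is the theorem.

\emph{Step 3: the Gaussian case $m=0$.} With $t=\mathrm{diag}(t_j)$ we have $P_0^2\,\det(1+(1-A)t)=1$. The determinant has no zeros in the polydisc and is affine in each $t_j$. Its logarithmic derivative in $t_j$ is therefore at most $(1-|t_j|)^{-1}$ in modulus, which gives the first two claims.

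For the third, let $\Theta=-t(1+t)^{-1}$, so that $\re\Theta>-\frac12$. Put $z=(1+A\Theta)^{-1}u'$ and $y=-\Theta z$. Then $z=Ay+u'$, and Gaussian integration gives $P^O_0/P_0=e^{-u'\cdot y/2}$. We have
\[\bar y\cdot(\re A)y+\re(\bar y\cdot u')=\re(\bar y\cdot z)\le\tfrac12\|z\|^2 .\]
Since $\re(y\cdot u')+\re(\bar y\cdot u')=2\re y\cdot\re u'$, it follows from \eqref{adm2} that
\[-\re(u'\cdot y)\le\tfrac12\|z\|^2-\bar y\cdot(\re A)y-2\re y\cdot\re u'\le\rho .\]

\emph{Step 4: the inductive step.} Assume \eqref{induct} for $m-1$, and fix $t_{m+1},\dots,t_n$. Let $p(t_m)$ be $P_{m-1}$ divided by its value at $t_m=0$. Integrating the derivative bound along a radius gives $|p|\le(1-|t_m|)^{-1/2}$. Now apply \eqref{bohr} with $f=2(1-|t_j|)\,\partial_{t_j}P_{m-1}/P_{m-1}$ for $j>m$, and with $f=e^{-\rho/2}P^O_{m-1}/P_{m-1}$. This yields \eqref{induct} for $m$.
\end{proof}

\section{The Coulomb Phase}\label{sec:coulomb}
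In this section we prove part 3 of Theorem \ref{main}. Fix $\tau$, and suppose that $\lambda=\lambda(\tau)\ge1$. We regard a pair of cochains as a cochain with coefficients in $\RR^2$, and give $\RR^2$ the Euclidean norm $|(p,q)|^2=N|p+q\tau|^2/\tau_2$. The $\ell^2$ and $\ell^1$ norms $\|\cdot\|$ and $\|\cdot\|_1$ of such pairs are formed with this norm. Non-zero vectors of $\ZZ^2$ have length at least $\sqrt\lambda$, and the area form is $N$ times the determinant. Hence
\begin{equation}\label{bounds}
\pi c_0\|\Sigma_\perp\|^2\le E_\tau(\Sigma)\le K\|\Sigma_\perp\|^2,\qquad|B(\Sigma,\Sigma')|\le K\|\Sigma\|\|\Sigma'_\perp\|,\qquad|I(\Sigma,\Sigma')|\le K\|\Sigma\|\|\Sigma'\| .
\end{equation}
Set $a_0=c_0/16$, so that $a_0\|\d\Sigma\|^2\le c_0\|\Sigma_\perp\|^2$. We will split this much of the Coulomb energy off as a mass term for the currents.

\subsection{Factoring the Sum over Currents}
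Let $\mathcal J$ be the group of closed $\ZZ^2$-valued $3$-cochains. We work in the convolution algebra $\ell^1(\mathcal J)$, with basis $\delta_J$. Introducing an auxiliary fugacity $\zeta$, define
\[\Xi=\sum_{J\in\mathcal J}\zeta^{|\supp J|}e^{-a_0\|J\|^2}\delta_J .\]
The following lemma plays the role of the expansion into ensembles of currents in \cite{FS}. It produces a single product rather than a convex combination of products, which is essential when the weights are complex.

\begin{lemma}\label{factor}
There is an absolute constant $K_0$ with the following property. For every sufficiently large $\vartheta$ there is $\lambda_1$ such that, if $\lambda\ge\lambda_1$ and $|\zeta|\le e^{a_0\lambda/2}$, then
\[\Xi=z_1\,(1+\mathcal R)\prod_{j=1}^n\big(1+v_j(\delta_{\d\Sigma_j}+\delta_{-\d\Sigma_j})\big),\qquad z_1\in\CC^\times,\quad\|\mathcal R\|_{\ell^1(\mathcal J)}\le\tfrac12 .\]
Each index $j$ has a position $x_j\in X$ and an integer size $s_j\ge1$, and:
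\begin{enumerate}
\item $\Sigma_j$ is an integer sheet supported within distance $3s_j$ of $x_j$, with $\|\Sigma_j\|\le Ks_j^2$;
\item $|v_j|\le e^{-\vartheta s_j}$;
\item at most $e^{K_0s}$ indices have a given position and size $s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call two sites adjacent if they are at distance $1$. There are at most $e^{Ks}$ currents $J$ with $\|J\|_1\le s$ which are supported in some connected set of at most $s$ sites containing a given site. Indeed, there are at most $K^s$ such sets, and $\sum_{z\in\ZZ^2}e^{-|z|}\le K$ because $\lambda\ge1$.

The connected components of a closed current are closed. So $\Xi$ is a polymer partition function with $R=1$, whose polymers are the non-zero currents with connected support. Their activities have modulus at most $e^{-a_0\|J\|^2/2}\le e^{-a_0\sqrt\lambda\|J\|_1/2}$. For $\lambda$ large, Theorem \ref{KP} therefore applies with $D(J)=2(\vartheta+3)\|J\|_1$. We apply it after evaluating at each unitary character of $\mathcal J$; by absolute convergence the resulting identity holds in $\ell^1(\mathcal J)$.

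To a cluster $(J_1,\dots,J_l)$ assign its total current $J$, the integer $s=\lceil\sum\|J_i\|_1\rceil$, and the first site $x$ of its support in some fixed ordering of $X$. Reversing all the currents does not change its weight. Collecting terms, we find that $\Xi$ is a non-zero constant times
\[\prod_{(x,s,\pm J)}\exp\big(u_{x,s,J}(\delta_J+\delta_{-J})\big),\qquad|u_{x,s,J}|\le e^{-(\vartheta+3)s}.\]

Next we claim that, for $0<|u|\le\frac1{12}$, there are numbers $v_l$ with $|v_l|\le(12|u|)^l$ such that
\begin{equation}\label{refactor}
u(z+z^{-1})=\text{constant}+\sum_{l\ge1}\log\big(1+v_l(z^l+z^{-l})\big).
\end{equation}
To see this, work in the Banach algebra of Laurent series with norm $\sum_l|f_l|(12|u|)^{-|l|}$. Consider series $f=\sum_{l\ge1}f^{(l)}$ of norm at most $\frac14$, where $f^{(l)}=v_l(z^l+z^{-l})$. Send $f$ to $u(z+z^{-1})$ plus the non-constant part of $\sum_l\big(f^{(l)}-\log(1+f^{(l)})\big)$. This map has Lipschitz constant at most $\frac13$, and its values have norm at most $\frac16+\frac1{12}=\frac14$. Its fixed point solves \eqref{refactor}, with a constant of modulus at most $K\sum_l|v_l|$.

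Substitute $z=\delta_J$. Up to a non-zero constant, $\Xi$ becomes an absolutely convergent product of factors $1+v(\delta_{lJ}+\delta_{-lJ})$ indexed by $(x,s,\pm J,l)$. Give this factor position $x$ and size $ls$. Properties 2 and 3 then hold. Let $1+\mathcal R$ be the product of the factors of size at least $L/10$. For $\vartheta$ large, their coefficients satisfy
\[\sum2|v|\le2L^4\sum_{s\ge L/10}e^{(K_0-\vartheta)s}\le\tfrac14\]
for every $L$, so $\|\mathcal R\|\le\frac12$.

Finitely many factors remain. The current of the $j^{\text{th}}$ has $\ell^1$ norm at most $s_j$, and lies within distance $s_j<L/10$ of $x_j$. It is therefore a $1$-cycle of the dual lattice inside an embedded cube. Contracting the cube along the four coordinate directions in turn gives a sheet $\Sigma_j$ with property 1.
\end{proof}

\subsection{Expectation Values in the Dyon Gas}
Let $E$ be a complex-valued symmetric bilinear form on $\mathcal V$ such that
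\begin{equation}\label{near}
|(E-E_\tau)(\Sigma,\Sigma')|\le c_0\|\Sigma_\perp\|\|\Sigma'_\perp\| .
\end{equation}
We allow $E\neq E_\tau$ so that we can later make $\tau_1$ and $\tau_2$ slightly complex. A \emph{source} is a real-linear map $\ell\colon\mathcal V\to\CC$ which takes values in $2\pi i\ZZ$ on closed integer sheets. In particular $\re\ell(\Sigma)$ depends only on $\Sigma_\perp$. Put
\[\mathcal G(\ell)=\sum_{\Sigma\in\mathcal S}\zeta^{|\supp\d\Sigma|}\,\omega(\Sigma)\,e^{-E(\Sigma)+\ell(\Sigma)} .\]

\begin{prop}\label{subgauss}
There is an absolute constant $\lambda_1$ such that, if $\lambda(\tau)\ge\lambda_1$ and $|\zeta|\le e^{a_0\lambda/2}$, then $\mathcal G(0)\ne0$ and
\[|\mathcal G(\ell)|\le3e^{K\|\ell\|^2}|\mathcal G(0)|\qquad\text{for every source }\ell .\]
\end{prop}

\begin{proof}
Let $E'(\Sigma)=E(\Sigma)-a_0\|\d\Sigma\|^2$. By \eqref{bounds} and \eqref{near},
\[\re E'(\Sigma)\ge c_0\|\Sigma_\perp\|^2,\qquad|E'(\Sigma,\Sigma')|\le K\|\Sigma_\perp\|\|\Sigma'_\perp\| .\]
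Define a bounded functional $\Phi_\ell$ on $\ell^1(\mathcal J)$ by $\Phi_\ell(\delta_{\d\Sigma})=\omega(\Sigma)e^{-E'(\Sigma)+\ell(\Sigma)}$ for integer $\Sigma$, and by $\Phi_\ell(\delta_J)=0$ if $J$ bounds no integer sheet. Then $\mathcal G(\ell)=\Phi_\ell(\Xi)$.

Let $\Pi$ be the finite product in Lemma \ref{factor}. It is enough to prove that $\Phi_0(\Pi)\ne0$ and that
\begin{equation}\label{dia}
|\Phi_\ell(\delta_J\Pi)|\le e^{K\|\ell\|^2}|\Phi_0(\Pi)|\qquad\text{for every }J\in\mathcal J .
\end{equation}
Indeed, we then have $|\Phi_0((1+\mathcal R)\Pi)|\ge\frac12|\Phi_0(\Pi)|$ and $|\Phi_\ell((1+\mathcal R)\Pi)|\le\frac32e^{K\|\ell\|^2}|\Phi_0(\Pi)|$. The left side of \eqref{dia} vanishes unless $J=\d\Sigma'$ for an integer sheet $\Sigma'$, so we assume that this is the case.

\emph{Step 1: the covariance.} Order the indices so that $s_1\le\dots\le s_n$. Define a symmetric matrix $C$ and a vector $u$ by
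\begin{align*}
C_{ij}&=\delta_{ij}+2E'(\Sigma_i,\Sigma_j)+2\pi iB(\Sigma_i,\Sigma_j)\qquad\text{for }i\le j,\\
u_i&=2E'(\Sigma_i,\Sigma')+2\pi iB(\Sigma_i,\Sigma')-\ell(\Sigma_i).
\end{align*}
So in each pair, the field of the larger loop is integrated over the sheet of the smaller. Write $\Sigma_\nu=\sum_j\nu_j\Sigma_j$. Expanding $\Pi$ and using \eqref{cocycle} repeatedly, we obtain
\begin{equation}\label{reduce}
\Phi_\ell(\delta_{\d\Sigma'}\Pi)=\omega(\Sigma')\,e^{-E'(\Sigma')+\ell(\Sigma')}\,\mathcal Z(u).
\end{equation}
Here $\mathcal Z$ is the function of Theorem \ref{key}, formed with the activities $v_j'=v_j\,\omega(\Sigma_j)\,e^{1/2+\pi iB(\Sigma_j,\Sigma_j)}$. We take $M_j=e^{\kappa s_j}$. Below, $\varepsilon$ denotes quantities which depend only on $\kappa$ and tend to zero as $\kappa\to\infty$.

\emph{Step 2: the operator bound.} For real $\nu$, equation \eqref{flip} gives
\[(C\nu+u)_i=\nu_i+\ell'(\Sigma_i)-2\pi i\sum_{j<i}I(\Sigma_i,\Sigma_j)\nu_j,\qquad\ell'=(2E'+2\pi iB)(\,\cdot\,,\Sigma_\nu+\Sigma')-\ell .\]
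We estimate the three terms in the norm $\|\cdot\|_M$. The first is at most $e^{-\kappa}\|\nu\|$.

For the second, $\|\ell'\|\le K\|(\Sigma_\nu+\Sigma')_\perp\|+\|\ell\|$. By Cauchy--Schwarz on the support of each $\Sigma_i$, and properties 1 and 3 of Lemma \ref{factor},
\[\sum_iM_i^{-2}|\ell'(\Sigma_i)|^2\le\|\ell'\|^2\,\sup_x\sum_{i\,:\,x\in\supp\Sigma_i}M_i^{-2}\|\Sigma_i\|^2\le K\|\ell'\|^2\sum_{s\ge1}s^8e^{(K_0-2\kappa)s}\le\varepsilon\|\ell'\|^2 .\]

For the third, consider the triangular matrix with entries $M_i^{-1}I(\Sigma_i,\Sigma_j)$ for $j<i$. Because $s_j\le s_i$, such an entry has modulus at most $Ks_i^4e^{-\kappa s_i}$, and it vanishes unless $\dist(x_i,x_j)\le9s_i$. All absolute row and column sums are therefore at most $K\sum_ss^9e^{(K_0-\kappa)s}$. So this matrix has operator norm at most $\varepsilon$. Altogether, for real $\nu$,
\[\|C\nu+u\|_M\le\varepsilon\big(\|\nu\|+\|(\Sigma_\nu+\Sigma')_\perp\|+\|\ell\|\big).\]
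For complex $\nu=\nu'+i\nu''$, apply this to $\nu'$, and apply its special case $\Sigma'=0$, $\ell=0$ to $\nu''$. We get
\begin{equation}\label{lhs}
\|C\nu+u\|^2_M\le\varepsilon\big(\|\nu\|^2+\|(\Sigma_{\nu''})_\perp\|^2+\|(\Sigma_{\nu'}+\Sigma')_\perp\|^2+\|\ell\|^2\big).
\end{equation}

\emph{Step 3: admissibility.} Let $K_1=1+1/c_0$ and $\rho=2\re E'(\Sigma')-2\re\ell(\Sigma')+K_1\|\ell\|^2$. Since $B$ is real, the right side of \eqref{adm} equals
\begin{multline*}
\|\nu\|^2+2\re E'(\Sigma_{\nu''})+2\re E'(\Sigma_{\nu'}+\Sigma')-2\re\ell(\Sigma_{\nu'}+\Sigma')+K_1\|\ell\|^2\\
\ge\|\nu\|^2+2c_0\|(\Sigma_{\nu''})_\perp\|^2+c_0\|(\Sigma_{\nu'}+\Sigma')_\perp\|^2+\|\ell\|^2 .
\end{multline*}
Fix $\kappa$ so large that this dominates \eqref{lhs}. Then $(u,\rho)$ is admissible, and taking $\Sigma'=0$ and $\ell=0$ shows that $(0,0)$ is admissible. Next fix $\vartheta$ so large that $|v_j'|\le M_j^{-4}/100$, and let $\lambda_1$ be given by Lemma \ref{factor}.

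Theorem \ref{key} now shows that $\Phi_0(\Pi)=\mathcal Z(0)\neq0$. Together with \eqref{reduce} it gives $|\Phi_\ell(\delta_{\d\Sigma'}\Pi)|\le e^{K_1\|\ell\|^2/2}|\mathcal Z(0)|$, which is \eqref{dia}.
\end{proof}

\subsection{The Photon}
Suppose that $\lambda\ge\lambda_1$, and take $E=E_\tau$. Propositions \ref{gas} and \ref{subgauss}, at $\zeta=1$, show that $Z(\tau)\neq0$. Write $[-]_\zeta$ for the normalized expectation in the gas.

Let $\ell$ be a complex-valued linear function of $\Sigma_\perp$. Every complex multiple of $\ell$ is a source, so Proposition \ref{subgauss} and Cauchy's estimate give $|[\ell^2]_\zeta|\le K\|\ell\|^2$ for $|\zeta|\le e^{a_0\lambda/2}$. This expectation is holomorphic in $\zeta$. It vanishes at $\zeta=0$, where only $\Sigma=0$ contributes. The Schwarz lemma therefore shows that the vacuum polarization is small:
\begin{equation}\label{polar}
|[\ell^2]_1|\le Ke^{-a_0\lambda/2}\|\ell\|^2 .
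\end{equation}

Now apply Proposition \ref{gas} with $Y=(a,0)$, for $a\in C^2$. It gives
\[\langle e^{2\pi iQ(a,b)}\rangle_\tau=e^{-\pi NH(a_\perp)/\tau_2}\,[e^\ell]_1,\qquad\ell=-2E_\tau(Y,\cdot)-2\pi iB(Y,\cdot).\]
This $\ell$ depends only on $\Sigma_\perp$, and $\|\ell\|^2\le K\|Y\|^2=KN\|a\|^2/\tau_2$. Comparing terms of second order in $a$ and using \eqref{polar},
\[\langle Q(a,F)^2\rangle_\tau=g^2\big(H(a_\perp)+O(e^{-a_0\lambda/2})\|a\|^2\big).\]
Put $f=Qa$. Then $a=\ast H^{-1}f$, so $H(a_\perp)=\langle f,(H^{-1}f)_\parallel\rangle$. The covariance of $F$ is symmetric, so it equals $g^2$ times the operator $f\mapsto(H^{-1}f)_\parallel$, up to an error of operator norm $O(g^2e^{-a_0\lambda/2})$. By translation invariance the same estimate holds for the symbols. Since $H(k)=1+O(|k|)$ and $e^{ik_\mu}-1=ik_\mu+O(|k|^2)$, the symbol of $f\mapsto(H^{-1}f)_\parallel$ is $P(k)+O(|k|)$. This is the formula in Theorem \ref{main}.

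In any infinite-volume limit of the two-point function, the same estimate holds for almost every $k$, by weak-$*$ convergence of the symbols. The entry of $P(k)$ corresponding to $\langle F_{12}F_{12}\rangle$ is $(k_1^2+k_2^2)/|k|^2$. If $\lambda_+$ is large enough, the limiting symbol therefore has no representative that is continuous at $k=0$. So the two-point function is not absolutely summable.

\subsection{The Perimeter Law}
We have an upper bound on loop operators throughout the Coulomb region. We will combine it with a lower bound at a single point where the weights are positive, and propagate the lower bound by analyticity. In this subsection $K'$ may depend on $N$, $e$, $m$ and on compact sets of couplings, but not on $\gamma$ or $L$.

Take $\lambda_+\ge2\lambda_1$. Since $\lambda(\tau)\le2N/\sqrt3$ for all $\tau$, we may assume that $N\ge\frac{\sqrt3}2\lambda_+>\lambda_1$. The set $U=\{\lambda>\lambda_1\}$ is then the complement of a locally finite family of disjoint closed horodiscs. So $U$ is connected, and it contains the $\SL$-orbit of $i$.

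\begin{lemma}\label{upper}
There is a neighbourhood of $U$ in $\CC^2$, independent of $\gamma$ and $L$, to which $\langle W_{e,m}(\gamma)\rangle_\tau$ extends holomorphically as a function of $(\tau_1,\tau_2)$. On compact subsets of it, $|\langle W_{e,m}(\gamma)\rangle|\le e^{K'|\gamma|}$ for $L$ large depending on $\gamma$.
\end{lemma}

\begin{proof}
In the sum in Proposition \ref{gas}, only $E_\tau$ depends on $\tau$. It is holomorphic in $(\tau_1,\tau_2)$, and satisfies \eqref{near} on a complex ball about each point of $U$ whose radius is independent of $L$. So Proposition \ref{subgauss} provides the extension.

Let $Y=(e\sigma,m\sigma)/N$. By \eqref{flip} and \eqref{dress}, for integer $\Sigma=(\tn,n)$ we have
\[B(Y,\Sigma)=B(\Sigma,Y)+Q(\sigma,m\tn-en)\equiv B(\Sigma,Y)+(h\gamma,m\tn-en)\pmod\ZZ .\]
Hence $\langle W_{e,m}(\gamma)\rangle=e^{-\pi iB(Y,Y)-E_\tau(Y)}\,\mathcal G(\ell)/\mathcal G(0)$ at $\zeta=1$, where $\ell$ is the source
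\[\ell(\Sigma)=-2E_\tau(\Sigma,Y)-2\pi iB(\Sigma,Y)-2\pi i(h\gamma,m\tn-en).\]
The prefactor has modulus at most $1$, and $\|\ell\|^2\le K'(\|\sigma_\perp\|^2+|\gamma|)$.

Finally, $\|\sigma_\perp\|^2\le K\min_{f\in C^2_\cl}\|\sigma-f\|^2=K\langle\gamma,\Delta^{-1}\gamma\rangle$, where $\Delta$ is the positive lattice Laplacian. As $L\to\infty$ this converges to the same expression on $\ZZ^4$. There the Green's function is $O((1+|x|)^{-2})$, so the limit is at most $K|\gamma|$. Proposition \ref{subgauss} gives the bound.
\end{proof}

\begin{lemma}\label{lower}
If $N$ exceeds an absolute constant, then $\langle W_{e,0}(\gamma)\rangle_{\tau=i}\ge e^{-K'|\gamma|}$ for $L$ large depending on $\gamma$.
\end{lemma}

\begin{proof}
For a lattice $\Lambda'$ and a positive definite form $A$, let $f(x)$ be the expectation of $e^{2\pi i\langle x,b\rangle}$ for the probability weights proportional to $e^{-\pi A(b)}$ on $\Lambda'$. Poisson summation and symmetry give $e^{-\pi A^{-1}(x)}\le f(x)\le1$. Regev and Stephens-Davidowitz \cite{RS} prove, in terms of the dual lattice, the following three facts. First, $f(x)^2f(y)^2\le f(x+y)f(x-y)$. Second, $f$ is non-decreasing in $A$. Third, $f$ does not decrease when $\Lambda'$ is replaced by a sublattice of finite index.

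Take $\Lambda'=\Lambda$ and $A=H/N$. By \eqref{dress} our expectation value is $f(e(x_0+x_1))$, where $\langle x_0,b\rangle=(\sigma,b)/N$ and $\langle x_1,b\rangle=(h\gamma,b)/N$. We have $f(x_1)\ge e^{-K|\gamma|}$. Since $f(x+y)\ge f(x)^2f(y)^2$, it remains to show that $f(x_0)\ge e^{-K'|\gamma|}$.

Choose a box containing the rectangle, and take $L$ much larger than the box. Decrease $A$ to the diagonal form which is $c_0/N$ on the plaquettes of the box and $\epsilon$ on the others, and let $\epsilon\to0$. The fibres of restriction to the box have asymptotically equal mass. So the limit is the $\ZZ_N$ Villain theory on the box, with free boundary conditions and inverse coupling $c_0N/2\pi$. Its lattice is $\d C^1_\ZZ+NC^2_\ZZ$, formed on the box. Enlarging this to $\frac1l\d C^1_\ZZ+NC^2_\ZZ$ and letting $l\to\infty$, we find that $f(x_0)$ is at least the Wilson loop expectation in the $U(1)$ Villain theory on the box, at the same coupling.

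By the theorem of Guth \cite{Guth} and Fr\"ohlich--Spencer \cite{FS}, at sufficiently large inverse coupling the infinite-volume limit of this expectation is at least $e^{-K'|\gamma|}$. Taking the box large completes the proof.
\end{proof}

We can now finish the proof of part 3, enlarging $\lambda_+$ so that Lemma \ref{lower} applies. Given $(e,m)$, choose $G\in\SL$ with $qe+rm=0$. By Corollary \ref{duality}, $\langle W_{e,m}\rangle_{Gi}$ is the expectation of a pure Wilson loop at $\tau=i$. Choose a compact connected set $\mathcal K'\subset U$ containing $\mathcal K$ and $Gi$. By the two lemmas, the functions
\[\psi=|\gamma|^{-1}\log|\langle W_{e,m}(\gamma)\rangle|-K'\]
are plurisubharmonic and non-positive on a fixed complex neighbourhood of $\mathcal K'$, and they are uniformly bounded below at $Gi$. We must bound $\int_{\mathcal K}|\psi|$ uniformly.

If $\psi\le0$ is subharmonic near the closed unit disc, then $\int_{-1/2}^{1/2}|\psi(x)|\,dx\le K|\psi(0)|$. Indeed, the mean value inequality gives a point $z$ with $|z|=\frac14$, $\im z\ge\frac18$ and $|\psi(z)|\le3|\psi(0)|$. Harmonic measure of the upper half-disc, seen from $z$, has density bounded below on $[-\frac12,\frac12]$, and the inequality follows.

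Apply this on the complexification of each real line through a real point $\tau$, and integrate over directions. For a fixed small $\delta$ and all $\tau$ near $\mathcal K'$, we obtain
\[\int_{|\tau'-\tau|<\delta}|\psi(\tau')|\,d\tau'_1\,d\tau'_2\le K'|\psi(\tau)| .\]
This bounds the integral over the disc of radius $\delta$ about $Gi$. After averaging over $\tau$, it also bounds the integral over a disc of radius $\delta/4$ by a constant times the integral over any such disc which meets it. Finitely many chains of these discs, starting at $Gi$, cover $\mathcal K$. This completes the proof of part 3 of Theorem \ref{main}.\qed

\section{Oblique Confinement}\label{sec:massive}
We first prove part 2 of Theorem \ref{main} for $(p,q)=(1,0)$, and then apply duality. So suppose that $t=\pi\tau_2/N=\pi/\lambda_{1,0}(\tau)$ exceeds a large absolute constant.

\subsection{The Expansion in the Higgs Phase}
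Fix absolute constants $\eta>0$ and $R\ge3$ such that the matrix kernel of $H$ satisfies
\begin{equation}\label{tail}
\sup_x\sum_{y\,:\,\dist(x,y)>R}|H(x,y)|\,e^{\eta\dist(x,y)}\le c_0/4 .
\end{equation}
Call a pair of sites \emph{near} if their distance is at most $R$, and \emph{far} otherwise. The part $H_R$ of $H$ coming from near pairs, including the diagonal, satisfies $H_R\ge3c_0/4$.

For $S\subset X$, let $\tree(S)$ be the least total length of a tree with vertex set $S$. A walk around this tree orders $S$ along a path of length at most $2\tree(S)$. This gives the first of the two entropy bounds
\begin{equation}\label{entropy}
\sum_{S\ni x,\ |S|=n}e^{-\eta\tree(S)/2}\le K^n,\qquad\sum_{b\in C^2_\ZZ,\ \supp b\subset S}e^{-\|b\|^2}\le K^{|S|}.
\end{equation}

We will study the sums
\begin{equation}\label{sum}
\sum_{b\in\Lambda+m\sigma}\chi(b)\,e^{-tH(b)},\qquad\chi(b)=\exp\Big(\frac{\pi i\tau_1}NQ(b)+\frac{2\pi ie}NQ(\sigma,b)+\langle f,b\rangle\Big),
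\end{equation}
where $f$ is a complex cochain whose components have modulus at most $1$, and the pairing is extended bilinearly. For $f=0$ this sum is $Z(\tau;e\sigma,m\sigma)$, up to a phase. The function $\chi$ is multiplicative over configurations whose supports are more than $R$ apart, and $|\chi(b)|\le e^{\|b\|^2}$.

An integer cochain $b$ lies in $\Lambda+m\sigma$ exactly when $\d b\equiv m\gamma\pmod N$ and $(\d b-m\gamma)/N$ vanishes in the finite group $C^3_{\cl,\ZZ}/\d C^2_\ZZ$. We impose the second condition by inserting $\psi((\d b-m\gamma)/N)$ and averaging over the characters $\psi$ of this group.

Now expand
\[e^{-tH(b)}=e^{-tH_R(b)}\sum_\Gamma\prod_{xy\in\Gamma}u_{xy},\qquad u_{xy}=e^{-2t\,b(x)\cdot H(x,y)b(y)}-1,\]
where $\Gamma$ runs over sets of far pairs in $\supp b$. The near pairs and the pairs in $\Gamma$ form a graph on $\supp b$, and its components split $b$ into \emph{pieces}. At any site, at most one piece has non-zero differential.

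Suppose first that $m=0$. Then every piece is closed modulo $N$. For each $\psi$ we obtain a polymer partition function whose polymers are the non-zero integer cochains which are closed modulo $N$, with activities
\[z(b)=\psi(\d b/N)\,\chi(b)\,e^{-tH_R(b)}\sum_{\Gamma\,:\text{ one piece}}\ \prod_{xy\in\Gamma}u_{xy}.\]
For such $\Gamma$ we have $\tree(\supp b)\le R\|b\|^2+\sum_{xy\in\Gamma}\dist(x,y)$. The inequality $1+A(e^w-1)\le e^{Aw}$, valid for $A\ge1$ and $w\geq0$, combines with \eqref{tail} to give
\[\prod_{xy\text{ far}}\big(1+e^{\eta\dist(x,y)}|u_{xy}|\big)\le e^{c_0t\|b\|^2/4}.\]
It follows that, for large $t$,
\begin{equation}\label{activity}
|z(b)|\le\exp\big(-c_0t\|b\|^2/4-\eta\tree(\supp b)\big).
\end{equation}
By \eqref{entropy}, Theorem \ref{KP} applies with $D(b)=\frac\eta2(\tree(\supp b)+R)$. Therefore
\begin{equation}\label{clusters}
\sum_{\mathcal C\,:\,x\in\supp\mathcal C}|\varphi(\mathcal C)|\,e^{\eta\diam(\mathcal C)/2}\le1 .
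\end{equation}

Call a cluster \emph{small} if its diameter is less than $L/10$. The other clusters contribute at most $L^4e^{-\eta L/20}$ in total. For a polymer in a small cluster, $\d b/N$ is a cycle in an embedded cube, so $\psi(\d b/N)=1$. Thus for $m=0$ and large $L$, the sum \eqref{sum} equals
\begin{equation}\label{logZ}
\big(1+O(L^4e^{-\eta L/20})\big)\exp\sum_{\mathcal C\text{ small}}\varphi(\mathcal C),
\end{equation}
uniformly in $f$. In particular $Z(\tau)\ne0$.

Take $e=0$. The truncated correlation function of $b$ at $n$ plaquettes is the corresponding derivative of the logarithm of \eqref{logZ} at $f=0$. A small cluster contributes only if its support contains the base points of all these plaquettes. If they form a set of diameter $D\le L$, then Cauchy's estimate and \eqref{clusters} bound the correlation function by $Kn!\,e^{-cD}$.

\subsection{Wilson and 't Hooft Operators}
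From now on $f=0$. The two propositions below complete the proof of part 2 for $(p,q)=(1,0)$.

\begin{prop}\label{perimeter}
If $m\equiv0\pmod N$, then $\big|\log|\langle W_{e,m}(\gamma)\rangle_\tau|\big|\le K|\gamma|$ for large $L$.
\end{prop}

\begin{proof}
Since $m\sigma\in\Lambda$, we may take $m=0$. Let $\mathcal C$ be a small cluster whose distance from $\supp\gamma$ exceeds $\diam(\mathcal C)+10$. Then $\sigma$ is closed on a cube around $\mathcal C$, so there $\sigma=\d\phi$ with $\phi$ integral. For each polymer $b$ of $\mathcal C$ we get $Q(\sigma,b)=(\phi,\d b)\in N\ZZ$. Hence $\varphi(\mathcal C)$ does not depend on $e$. By \eqref{clusters}, the remaining small clusters contribute at most
\[\sum_{x\in X}e^{-\eta(\dist(x,\supp\gamma)-10)/2}\le K|\gamma| .\]
The claim follows from \eqref{logZ}.
\end{proof}

\begin{prop}\label{arealaw}
If $m\not\equiv0\pmod N$, then $|\langle W_{e,m}(\gamma)\rangle_\tau|\le e^{-ct\area(\gamma)}$ for large $L$.
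\end{prop}

\begin{proof}
In the expansion of \eqref{sum}, let $b_0$ be the sum of the pieces which come within distance $1$ of $\supp\gamma$. Then $\d b_0\equiv m\gamma\pmod N$, and all the other pieces are polymers. Put $S=\supp b_0\cup\supp\gamma$, so that $|S|\le\|b_0\|^2+|\gamma|$. Because $\supp\gamma$ is connected, we have $\tree(S)\le|\gamma|+(R+1)\|b_0\|^2+\sum\dist(x,y)$, where the sum is over the pairs of $\Gamma$ in $\supp b_0$. The proof of \eqref{activity} then bounds the total weight of $b_0$ by
\[\exp\big(\eta|\gamma|-c_0t\|b_0\|^2/4-\eta\tree(S)\big).\]

Given $b_0$, the sum over the other pieces is the polymer partition function with the activities of certain polymers set to zero. All these polymers come within distance $R$ of $S$. By \eqref{clusters} and the proof of Proposition \ref{perimeter}, the ratio of this partition function to $Z(\tau)$ has modulus at most $e^{K(|S|+|\gamma|)}$. Hence
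\begin{equation}\label{surface}
|\langle W_{e,m}(\gamma)\rangle_\tau|\le e^{K|\gamma|}\sum_{b_0}\exp\big(-(c_0t/4-K)\|b_0\|^2-\eta\tree(S)\big).
\end{equation}

Suppose that $\diam(S)<L/10$. Then $b_0-m\sigma$ lifts to a finitely supported cochain on $\ZZ^4$ which is closed modulo $N$. The flux $\sum_{x_3,x_4}(b_0-m\sigma)_{34}(x)$ is therefore independent of $(x_1,x_2)$ modulo $N$, and so it vanishes modulo $N$. Since $m\not\equiv0$, the cochain $b_0$ is non-zero somewhere above each point of the rectangle. So in every term of \eqref{surface}, either $\|b_0\|^2\ge\area(\gamma)$ or $\tree(S)\ge L/10$.

Extract the factor $e^{-c_0t\|b_0\|^2/8-\eta\tree(S)/2}$ from each term. What remains sums to at most $e^{K|\gamma|}$, by \eqref{entropy} and the inequality $\|b_0\|^2\ge|S|-|\gamma|$. Thus
\[|\langle W_{e,m}(\gamma)\rangle_\tau|\le e^{K|\gamma|}\big(e^{-c_0t\area(\gamma)/8}+e^{-\eta L/20}\big).\]
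Since $|\gamma|\le4\area(\gamma)$ and $t$ is large, the claim follows for large $L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, part 2]
Complete $(p,q)$ to $G=\left(\begin{smallmatrix}r&s\\ q&p\end{smallmatrix}\right)\in\SL$. Then $\lambda_{1,0}(G\tau)=\lambda_{p,q}(\tau)$, so for $\lambda_-$ small the results above apply at $G\tau$. By Corollary \ref{duality}, $Z(\tau)\neq0$ and
\[\langle W_{e,m}(\gamma)\rangle_\tau=\langle W_{re-sm,\;pm-qe}(\gamma)\rangle_{G\tau}.\]
Propositions \ref{perimeter} and \ref{arealaw} now give the two laws.

The same corollary gives $\langle e^{2\pi iQ(\alpha,b)/N}\rangle_\tau=Z(G\tau;r\alpha,-q\alpha)/Z(G\tau)$. Expanding the action, the right side has the form
\[e^{z_2H(\alpha)+z_3Q(\alpha)}\,\big\langle e^{z_4H(\alpha,b)+z_5Q(\alpha,b)}\big\rangle_{G\tau},\]
with constants $z_j$ depending only on $N$, $\tau$ and $G$. So the truncated correlations of $b$ at $\tau$ are obtained from those at $G\tau$ by applying a linear combination of $1$ and $Q^{-1}H$ in each argument. In order two, one also adds a linear combination of the kernels of $Q^{-1}$ and $Q^{-1}HQ^{-1}$. All these kernels decay exponentially, so exponential decay is preserved.
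\end{proof}

\begin{example}
At $\theta=\pi$ and large $g$ the condensate is $(p,q)=(-1,2)$, a bound state of two monopoles and a charge. The Wilson loop $W_{e,0}$ obeys an area law unless $2e\equiv0\pmod N$. So the loop of charge $N/2$ is deconfined at arbitrarily strong coupling. This is the pattern of one-form symmetry breaking predicted in \cite{HT}.
\end{example}

\subsection{The Strong Coupling Limit}
\begin{proof}[Proof of Corollary \ref{arith}]
We have
\[\lambda_{p,q}(\tau)=N\big((p+q\tau_1)^2/\tau_2+q^2\tau_2\big)\ge2N|q|\,|p+q\tau_1|,\]
with equality when $|q|\tau_2=|p+q\tau_1|$. If $\tau_1=-p/q$, then $\lambda_{p,q}=2\pi q^2/g^2$, which gives the first statement.

Almost every $\tau_1$ has unbounded partial quotients, so $|q|\,|p+q\tau_1|\to0$ along a sequence of its convergents $-p/q$. The vertical line above $\tau_1$ then meets infinitely many of the horodiscs $\{\lambda_{p,q}\le\lambda_-\}$ as $\tau_2\to0$. For non-proportional integer pairs we have $\lambda_{p,q}\lambda_{p',q'}\ge N^2$. So after leaving each of these horodiscs the line reaches a point where $\lambda=\lambda_{p,q}=N>\lambda_+$. This gives the second statement.

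Finally, let $\tau_1=(1+\sqrt5)/2$. For $q\neq0$, the inequality $|p^2+pq-q^2|\ge1$ implies that $|q|\,|p+q\tau_1|\ge\frac13$. Hence $\lambda_{p,q}\ge2N/3\ge\lambda_+$ for all $g$. For $q=0$ we have $\lambda_{p,0}\ge N^2g^2/2\pi\ge\lambda_+$, so part 3 of Theorem \ref{main} applies.
\end{proof}

\end{document}
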